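# Optimal decay for the wave equation on general asymptotically flat spacetimes without approximate stationarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In [M], Moschidis proved that on a broad class of radiating asymptotically flat spacetimes $(\mathcal M^{d+1},g)$, $d\ge3$, integrated local energy decay implies $\tau^{-1}$ decay for solutions of $\Box_g\phi=0$. He obtained the rate $\tau^{-d/2}$, with a small loss for even $d$, when the spacetime also has suitable almost Killing vector fields. We prove that integrated local energy decay alone implies the rate $\tau^{-(d+1)/2}$, and that this rate is optimal in every dimension. More generally, we determine the optimal rate in terms of the fall-off of $g$ at null infinity. In particular, Price's $\tau^{-3}$ upper bound holds on every $3+1$ dimensional Bondi–Sachs spacetime with a uniformly regular foliation and integrated local energy decay. The time derivatives of $g$ are only required to be bounded. The main tool is a mean value inequality for waves, which replaces all commutations in the near region.

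## 1. Introduction

We study the long time behaviour of solutions to

$$\Box_g\phi=0 \tag{1.1}$$

on asymptotically flat spacetimes, which may contain black holes or moving obstacles. The $r^p$-weighted energy method of Dafermos and Rodnianski [DR] divides this problem in two. The near region is described by an integrated local energy decay (ILED) estimate, and the far region by weighted energy estimates. Building on [DR] and on work of Schlue [S], Moschidis proved the following, where $\tau$ is a hyperboloidal time function.

**Theorem** (Moschidis [M], informal version). *Let $(\mathcal M^{d+1},g)$, $d\ge3$, be a radiating asymptotically flat spacetime satisfying an ILED estimate with finite loss of derivatives. Then solutions of (1.1) with regular and localised data decay essentially like $\tau^{-1}$.*

*Suppose also that there are two vector fields with timelike span and decaying deformation tensors, that the horizon is non-degenerate, and that certain elliptic estimates hold uniformly. Then $|\phi|\lesssim\tau^{-d/2}$ and $|\nabla\phi|\lesssim\tau^{-(d+1)/2}$ for odd $d$. For even $d$, both are $O(\tau^{-d/2+\varepsilon})$.*

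We show that none of the additional hypotheses is needed, and we find the best rate.

**Theorem** (informal version). *Under asymptotic flatness and ILED alone,*

$$|\phi|\lesssim \tau^{-1}(\tau+r)^{-\frac{d-1}2}\le\tau^{-\frac{d+1}2}$$

*in every dimension $d\ge3$. The same bound holds for all derivatives of $\phi$. If there is a single end and constants satisfy the boundary conditions, the derivatives gain a further factor $\tau^{-1}$. These rates cannot be improved in this class of spacetimes.*

### 1.1 Comparison with earlier approaches

On stationary backgrounds, sharp decay was established in [T, AAG, H1], among other works. Metcalfe, Tataru and Tohaneanu [MTT] derived Price's law from local energy decay on non-stationary backgrounds with $d=3$, and Looi [L] treated general fall-off rates. Both works assume that the coefficients remain bounded under the scaling vector field, so that $\partial_tg=O(t^{-1})$ on compact sets.

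Oliver [O] and Oliver and Sterbenz [OS] obtained $t^{-3/2}$ decay on radiating spacetimes with $d=3$, again assuming that $\partial_tg$ decays. Luk and Oh [LO] found precise tails in odd dimensions for ultimately stationary equations. Hintz [H2] treats all dimensions, and [H3] the Kerr setting, for operators which settle down to a stationary model.

When $\partial_tg$ does not decay, the rates known to us for general backgrounds are those of [DR, Y] and of the first half of the theorem of [M]. Faster decay is known for time-periodic, spatially compact perturbations, by spectral methods; see [K].

The non-stationary results with faster rates use that $\partial_t\phi$ decays faster than $\phi$, and then invert a stationary operator in the near region. If the metric oscillates for all time, there is no stationary operator to invert and no useful commutation vector field. Our argument uses neither.

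### 1.2 Statement of the main results

Set $\nu=\frac{d-1}2$. On Minkowski spacetime we use the coordinates $(u,r,\omega)$, where $u=t-r$ and

$$\eta=-du^2-2\,du\,dr+r^2g_{\mathbb S^{d-1}}.$$

The letter $Z$ denotes $\partial_u$, $D=r\partial_r$, or a rotation vector field $\Omega$, and $Z^\alpha$ denotes a word in these. We write $f=O(r^b)$ if $|Z^\alpha f|\le C_\alpha r^b$ for all $\alpha$, uniformly in $u$.

Let $(\mathcal M^{d+1},g)$, $d\ge3$, be a smooth Lorentzian manifold, possibly with boundary. It carries a time function $\tau\ge0$ with spacelike level sets $\Sigma_\tau$, and a function $r\ge1$, such that the sets $\{\tau\le\tau_1,\ r\le R\}$ are compact. We make the following assumptions.

**(G1) Asymptotic flatness.** For some large $R_0$, the set $\{r\ge R_0\}$ is a finite union of *ends*. Each end is identified with the region $\{r\ge R_0,\ \tau\ge0\}$ of Minkowski spacetime, where $\tau=u-\frac2{1+r}$. For some $a>0$,

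$$g^{-1}-\eta^{-1}=\sum_{Z,Z'}O(r^{-2-a})\,Z\otimes Z',\qquad \mu:=\Big(\frac{\det g}{\det\eta}\Big)^{1/4}=1+O(r^{-1}).$$

**(G2) Uniformity of the foliation.** On the ends, let $|\phi|_k=\sum_{|\alpha|\le k}|Z^\alpha\phi|$. Elsewhere, let $|\phi|_k=\sum_{j\le k}|\nabla^j\phi|_h$, where $h$ is a reference Riemannian metric. The two definitions are uniformly equivalent on $\{R_0\le r\le2R_0\}$.

On $\{r\le 2R_0\}$, the quantities $|g^{-1}|_h$ and $|\nabla^j\tau|_h$, $j\ge1$, are bounded. The sets $\{\tau_1\le\tau\le\tau_1+1,\ r\le2R_0\}$ have bounded volume and satisfy the Sobolev inequalities $\sup|\phi|_k^2\lesssim\int|\phi|_{k+d}^2$, uniformly in $\tau_1$.

**(G3) Boundary conditions.** A linear space of *admissible* smooth functions is fixed. It contains the smooth functions supported in the ends and is invariant under multiplication by smooth functions of $\tau$.

For every smooth $F$ vanishing near $\Sigma_0$, there is a unique admissible $GF$ which vanishes near $\Sigma_0$ and solves $\Box_gGF=F$. It is supported in the causal future of $\operatorname{supp}F$.

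**(ILED) Integrated local energy decay with loss of derivatives.** For all $k$, $R$ and $\varepsilon>0$ there are $k'$ and $C$ such that, for every admissible $\phi$ and every $\tau_*$,

$$\int_{\tau\le\tau_*,\,r\le R}|\phi|_k^2\le C\Big(\mathcal E_{k'}[\phi]+\int_{\tau\le\tau_*}r^2|\Box_g\phi|_{k'}^2\Big)+\varepsilon\int_{\tau\le\tau_*}r^{-2}|\phi|_k^2 .$$

Here

$$\mathcal E_k[\phi]=\int_{\Sigma_0}\big(r^{-2}|\phi|_{k+1}^2+r^{-1}|(D+\nu)\phi|_k^2\big).$$

Integrals are taken with respect to $d\mathrm{vol}_g$, and on $\Sigma_\tau$ with respect to $d\mathrm{vol}_g/d\tau$. Terms containing $D$ are omitted outside the ends.

For the improved estimate on derivatives only, we also use the following condition.

**(C)** There is a single end, and constant functions are admissible.

*Remark.* The metrics of [M] satisfy (G1), as the formula for $g^{-1}$ in [M, §3.2] shows; the functions $u$ and $\bar t$ used there are half of our $u$ and $\tau$. Assumptions (G2) and (G3) are our versions of the regularity and well-posedness conditions of [M, §8.1].

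The estimate (ILED1) of [M] implies (ILED). Indeed, its error term over $\{r\ge R_f\}$ is at most $C_kR_f^{-1}\int r^{-2}|\phi|_k^2$, and $R_f$ is arbitrary.

We say that $g$ has **order $\kappa\ge0$** if, on the ends,

$$\mu\,\Box_g\,\mu^{-1}=\Box_\eta+\sum_{|\alpha|\le2}O(r^{-2-\kappa})Z^\alpha .$$

Every metric satisfying (G1) has order $0$; see (2.2). The initial data are measured by

$$E_{\gamma,N}[\phi]=\sup_{\Sigma_0}\ r^\nu\Big((1+r^{\gamma-1})|\phi|_N+r^\gamma|(D+\nu)\phi|_N\Big).$$

Finally, put $T=1+\tau$ and

$$\Lambda_\gamma(T)=\begin{cases}T^{-\gamma}, & d\text{ odd, or }\gamma<\nu,\\ T^{-\nu}\log(1+T),& d\text{ even and }\gamma=\nu,\\ T^{-\nu},& d\text{ even and }\gamma>\nu.\end{cases}$$

**Theorem 1.1.** *Assume (G1)–(G3) and (ILED). Let $g$ have order $\kappa\ge0$, and let $0<\gamma\le1+\kappa$. For every $k$ there is an $N$ such that every admissible solution of (1.1) satisfies*

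$$|\phi|_k\lesssim E_{\gamma,N}[\phi]\ \Lambda_\gamma(T)\,(T+r)^{-\nu}. \tag{1.2}$$

*If (C) holds, then also*

$$|\partial_u\phi|_k+r^{-1}\sum_Z|Z\phi|_k\lesssim E_{\gamma,N}[\phi]\ T^{-1}\Lambda_\gamma(T)\,(T+r)^{-\nu}. \tag{1.3}$$

*Outside the ends, the left side of (1.3) is read as $\sum_{1\le j\le k+1}|\nabla^j\phi|_h$.*

**Theorem 1.2.** *For every $d\ge3$ and $\kappa\ge0$ there is a metric of order $\kappa$ on $\mathbb R^{1+d}$ which satisfies (G1)–(G3), (ILED) and (C), and is flat outside a strip $\{1\le u\le u_1\}$, with the following property. Some solution of (1.1) with compactly supported data satisfies*

$$\limsup_{t\to\infty}\ \frac{t^{\nu+j}\,|\partial_t^j\phi(t,0)|}{\Lambda_{1+\kappa}(t)}>0,\qquad j=0,1.$$

*Remark.* We do not optimise $N$, and we do not find the leading term of $\phi$. For stationary coefficients, or coefficients with a full expansion at null infinity, faster rates can hold [LO, H2]. Theorem 1.1 does not replace those results.

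### 1.3 Applications

**The general radiating class.** The choice $\kappa=0$, $\gamma=1$ gives the informal theorem above, with the rate $\tau^{-(d+3)/2}$ for derivatives under (C). The choice $\gamma=\frac12$ corresponds to the data with finite $r^2$-weighted energies used in [M]. It gives $\tau^{-d/2}$ in every dimension, with no loss.

**Price's law without stationarity.** Consider a metric in Bondi–Sachs form [BBM],

$$g=-\tfrac Vre^{2\beta}du^2-2e^{2\beta}du\,dr+r^2\mathfrak h_{AB}(d\omega^A-U^Adu)(d\omega^B-U^Bdu),$$

where $\det\mathfrak h=\det g_{\mathbb S^{d-1}}$, the quantities $V/r-1$ and $\mathfrak h-g_{\mathbb S^{d-1}}$ are $O(r^{-1})$, and $\beta,U=O(r^{-2})$. Then (G1) holds with $a=1$ and $\mu=e^\beta$, so $g$ has order $1$ by (2.2). For $d=3$, assumptions (G2), (G3) and (ILED) therefore imply

$$|\phi|_k\lesssim E_{2,N}[\phi]\,T^{-2}(T+r)^{-1}.$$

Neither the near geometry nor the gravitational radiation has to settle down.

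**Even dimensions.** If $d$ is even and $\kappa>\frac{d-3}2$, compactly supported data give the Minkowskian rate $\tau^{-(d-1)}$. This covers the metrics just described when $d=4$.

### 1.4 Outline of the paper and technical comments

Section 2 records the form of the wave operator. In Section 3 we combine (ILED) with the $p=1$ multiplier of [DR]. As in [S, M], commutation with $r\partial_r$ produces a term of favourable sign. Section 4 estimates the Minkowskian propagator in all dimensions.

Section 5 contains the main new step: a solution in a cylinder of size $\rho$ is bounded on the core of the cylinder by its $L^2$ average, uniformly in $\rho$. We compare $\phi$ with a flat solution on successively smaller scales. This follows the idea of large-scale regularity for elliptic equations, due to Avellaneda and Lin [AL].

Each comparison loses derivatives, so only finitely many are possible. We therefore first obtain the inequality with a small power loss. We then remove the loss by a dyadic decomposition of the source, similar to the one used for Schauder estimates in [W].

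In Section 6 we alternate between this inequality and the flat propagator. The alternation is modelled on [MTT, L, LO]. Section 7 proves Theorem 1.2.

## 2. Notational conventions and the wave operator

The integer $k\ge0$ is arbitrary. The integer $k'$ depends on $k$ and on fixed parameters, and may increase from line to line. Implicit constants depend only on these and on the constants in our assumptions. Functions are real valued, and subscripts $u,r$ denote derivatives.

We decrease $a$ so that $a\le\frac14$, $a$ is irrational, and $a\le\kappa$ if $\kappa>0$. We take $R_0\ge8$ so large that $t=u+r$ is a time function on the ends. Let $\chi(r)$ vanish for $r\le R_0$ and equal $1$ for $r\ge R_0+1$. Set

$$\|\phi\|_{k,b}^2=\int r^{2b}|\phi|_k^2 .$$

Let $\tilde D=D-r\tau_r\partial_u=D+O(r^{-1})\partial_u$. This vector field is tangent to $\Sigma_\tau$ and commutes with $\partial_u$ and $\Omega$. Replacing $D$ by $\tilde D$ in $|\cdot|_k$ gives an equivalent norm.

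We have

$$\Box_\eta=-2r^{-1}(D+\nu)\partial_u+r^{-2}\big(D^2+(d-2)D+\Delta_{\mathbb S^{d-1}}\big).$$

Since $\Box_g\phi=\operatorname{div}_\eta(g^{-1}d\phi)+2g^{-1}(d\log\mu,d\phi)$, assumption (G1) gives

$$\Box_g=\Box_\eta-2(\partial_u\log\mu)\partial_r+O(r^{-2})\partial_u+\sum_{1\le|\alpha|\le2}O(r^{-2-a})Z^\alpha. \tag{2.1}$$

The conjugated operator $P=\mu\Box_g\mu^{-1}$ equals $\operatorname{div}_\eta g^{-1}d-\mu^{-1}\operatorname{div}_\eta(g^{-1}d\mu)$. Hence

$$P=\Box_\eta+Q+W_u,\qquad Q=\sum_{|\alpha|\le2}O(r^{-2-a})Z^\alpha,\qquad W=2\big(\partial_r+\tfrac\nu r\big)(\mu-1)=O(r^{-2}). \tag{2.2}$$

In particular, both $P$ and $\Box_g$ have the form

$$-2r^{-1}(\tilde D+\nu)\partial_u+\sum_{|\alpha|\le2}O(r^{-2})Z^\alpha, \tag{2.3}$$

with no zeroth order term in the case of $\Box_g$.

*Remark.* The potential $W_u$ decays at the critical rate $r^{-2}$. It does not appear in the expansion of the conjugated operator in [M, §3.2], which describes metrics of order $a$. For a general area element it is present, and it produces the $\tau^{-(d+1)/2}$ tail in Theorem 1.2.

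Let $G_0$ be the forward solution operator of $\Box_\eta$. Suppose that $\psi$ is supported in one end and vanishes to high order on $\Sigma_0$. Extend it by zero to Minkowski spacetime, and put $f=P\psi$. Then

$$\psi=G_0\big(f-Q\psi+W\partial_u\psi\big)-\partial_uG_0(W\psi). \tag{2.4}$$

## 3. The $r$-weighted energy estimate

Put $L=r^\nu Pr^{-\nu}$. Then $L=L_0+Q'+W_u$, where $Q'$ has the same form as $Q$ and

$$L_0=-2\partial_u\partial_r+\partial_r^2+r^{-2}(\Delta_{\mathbb S^{d-1}}-c_d),\qquad c_d=\nu(\nu-1)\ge0.$$

In the next lemma and its proof, the measures are $du\,dr\,d\omega$ and, on hypersurfaces, $dr\,d\omega$.

**Lemma 3.1.** *For every $k$ there is an $R_k$ with the following property. Let $\Phi$ be supported in $\{r\ge R_k\}$, and let $\mathcal D=\{0\le\tau\le\tau_*,\ t\le t_*\}$. Then*

$$\int_{\mathcal D\cap\Sigma_{\tau_*}}r^{-2}|\Phi|_{k+1}^2+\int_{\mathcal D}r^{-2}|\Phi|_{k+1}^2\lesssim\int_{\Sigma_0}\big(r^{-2}|\Phi|_{k+1}^2+r^{-1}|D\Phi|_k^2\big)+\int_{\mathcal D}r^2|L\Phi|_k^2 .$$

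*Proof.* We first take $k=0$, and treat more generally $L_j=L-jr^{-1}\partial_r$ for a fixed $j\ge0$. Let

$$X=r\partial_r+f\partial_u,\qquad f=1+r^{-1/2},\qquad q=r^{-2}\big(|\nabla_\omega\Phi|^2+c_d\Phi^2\big).$$

Up to angular divergences,

$$-2L_0\Phi\,X\Phi=\partial_uJ^u+\partial_rJ^r+B,$$

where

$$\begin{aligned}
J^u&=(2r+f)\Phi_r^2+fq+\tfrac14r^{-2}\Phi^2,\\
J^r&=rq-r\Phi_r^2+2f\Phi_u^2-2f\Phi_u\Phi_r+\tfrac14r^{-1}\Phi^2,\\
B&=\Phi_r^2+q+r^{-3/2}(\Phi_u^2-\Phi_u\Phi_r)+\tfrac14r^{-2}\Phi^2-\tfrac12r^{-1}\Phi\Phi_r-\tfrac12r^{-2}\Phi\Phi_u .
\end{aligned}$$

For large $r$, the bulk term and the fluxes through the level sets of $\tau$ and $t$ satisfy

$$B\simeq r^{-2}|\Phi|_1^2+r^{-3/2}\Phi_u^2,\qquad J^u+\tau_rJ^r\simeq r^{-2}|\Phi|_1^2+r\Phi_r^2,\qquad J^u+J^r\simeq r^{-1}|\Phi|_1^2+\Phi_u^2 . \tag{3.1}$$

Call a term *negligible* if it is a divergence plus a bulk term, and its bulk term and two fluxes are bounded by $Cr^{-a}$ times the corresponding quantities in (3.1). We examine the remaining terms of $-2L_j\Phi\,X\Phi$.

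1. The term $Q'\Phi\,X\Phi$ is negligible. Indeed, up to an error bounded by $C|\Phi|_1^2$,
$$2Z_1Z_2\Phi\,Z_3\Phi=Z_1(Z_2\Phi Z_3\Phi)+Z_2(Z_1\Phi Z_3\Phi)-Z_3(Z_1\Phi Z_2\Phi).$$
So both the bulk term and the coefficients of the current in the fields $Z$ are bounded by $Cr^{-2-a}|\Phi|_1^2$. Moreover, $|Z\tau|\lesssim1$ and $|Zt|\lesssim r$.

2. The term $W_u\Phi\,X\Phi$ is negligible. The part $fW_u\Phi\Phi_u$ is bounded by $Cr^{-1/4}B$. For the other part, use
$$rW_u(\Phi^2)_r=\partial_u\big(rW(\Phi^2)_r\big)-\partial_r\big(rW(\Phi^2)_u\big)+(rW)_r(\Phi^2)_u .$$
The bulk term is bounded by $Cr^{-2}|\Phi\Phi_u|$. The fluxes are bounded by $Cr^{-1}|\Phi|(|\Phi_r|+r^{-2}|\Phi_u|)$ and $Cr^{-1}|\Phi|(|\Phi_r|+|\Phi_u|)$.

3. The term $2jr^{-1}\Phi_rX\Phi$ is the sum of $2j\Phi_r^2\ge0$ and a negligible term.

Since $|L_j\Phi\,X\Phi|\lesssim r|L_j\Phi|B^{1/2}$, integration over the compact set $\mathcal D\cap\{r\ge R_0\}$ proves the estimate for $k=0$, with $L_j$ in place of $L$.

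For general $k$, write $rL_0=-2\partial_uD+r^{-1}(D^2-D+\Delta_{\mathbb S^{d-1}}-c_d)$. Applying $D^j$ gives

$$(L_0-jr^{-1}\partial_r)D^j=(D+1)^jL_0+r^{-2}\sum_{i<j}\big(c_{ij}D+c'_{ij}\Delta_{\mathbb S^{d-1}}+c''_{ij}\big)D^i$$

for some constants. Every word of length $n$ can be written as $D^jY$, where $Y$ is a word in $\partial_u$ and $\Omega$. It follows that

$$|L_jD^jY\Phi|\lesssim|L\Phi|_n+r^{-2-a}|\Phi|_{n+1}+r^{-2}\sum_{Z^\beta}|Z^\beta\Phi|_1 .$$

The last sum runs over the words which are shorter than $n$, or have length $n$ and fewer than $j$ factors $D$. It includes the commutator with $W_u$.

Apply the case $k=0$ to each $D^jY\Phi$ with $n\le k$, in the lexicographic order of $(n,j)$. The last sum is controlled by the preceding steps. The middle term contributes at most $CR_k^{-2a}\int r^{-2}|\Phi|_{k+1}^2$ in total, and is absorbed when $R_k$ is large. ∎

**Proposition 3.2.** *Every admissible $\phi$ satisfies*

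$$\|\phi\|_{k,-1}^2\lesssim\mathcal E_{k'}[\phi]+\|\Box_g\phi\|_{k',1}^2 . \tag{3.2}$$

*Proof.* Assume that the right side is finite. Apply Lemma 3.1 to $r^\nu\mu\phi$, cut off to $\{r\ge R_k\}$, and let $t_*\to\infty$. This gives

$$\int_{\tau\le\tau_*}r^{-2}|\phi|_{k+1}^2\lesssim\mathcal E_k[\phi]+\|\Box_g\phi\|_{k,1}^2+\int_{\tau\le\tau_*,\,r\le R_k+1}|\phi|_{k+1}^2 .$$

In particular, the left side is finite. Bound the last term by (ILED) with $\varepsilon$ small, absorb the error, and let $\tau_*\to\infty$. ∎

This is the only use of (ILED).

## 4. Estimates for the flat propagator

Let $m=\nu$ if $d$ is even and $m=\kappa+2$ if $d$ is odd, so that $m\ge\frac32$. Sums over $R$ run over $1,2,4,\dots$. For a function $F$ on Minkowski spacetime, put

$$F_k(u,R)=\sup\{|F|_k(u,r,\omega):\ R/2\le r\le2R,\ \omega\in\mathbb S^{d-1}\}.$$

**Lemma 4.1.** *Let $F$ be sufficiently differentiable and supported in $\{u\ge0,\ r\ge1\}$.*

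*(i) For $j=0,1$,*

$$|\partial_u^jG_0F|_k(u,r,\omega)\lesssim\sum_R\int_0^\infty\frac{R\,\mathbf 1_{R\le s+2r}}{(1+s)^j}\Big(\frac R{s+R}\Big)^m\Big(\frac R{s+2r}\Big)^\nu F_{k'}(u-s,R)\,ds. \tag{4.1}$$

*(ii) Suppose that $|x|\lesssim\rho$ and that $t-|x|-u'\simeq\rho$ for all values $u'$ of $u$ on $\operatorname{supp}F$. Then, for $|\alpha|\le k$,*

$$|\partial_{t,x}^\alpha G_0F(t,x)|\lesssim\rho^{-2\nu-|\alpha|}\sum_RR^d\int F_{k'}(u',R)\,du'. \tag{4.2}$$

*Proof.* By a partition of unity, we may assume that $F$ is supported in $R/2\le r\le2R$.

Let $\Pi_\lambda(y)=y_+^\lambda/\Gamma(\lambda+1)$. This is an entire family of distributions, with $\Pi_\lambda'=\Pi_{\lambda-1}$, $\Pi_\lambda*\Pi_{\lambda'}=\Pi_{\lambda+\lambda'+1}$ and $\Pi_{-1}=\delta$. By Riesz's formula [R], $G_0F(t,x)$ is a non-zero constant times the analytic continuation to $\lambda=-\nu$ of

$$\int_{t'<t}\Pi_\lambda\big((t-t')^2-|x-x'|^2\big)F(t',x')\,dt'dx' .$$

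Let $(t,x)$ and $(t',x')$ have coordinates $(u,r,\omega)$ and $(u-s,y,\omega')$. Only $s\ge0$ contributes, and

$$(t-t')^2-|x-x'|^2=2q(z-y),\qquad q=s+r(1-\omega\cdot\omega'),\qquad z=\frac{s(s+2r)}{2q}\in\big[\tfrac s2,\tfrac s2+r\big].$$

Integrating in $y$ gives

$$G_0F=c\int_0^\infty\big(s(s+2r)\big)^{-\nu}\int_{\mathbb S^{d-1}}H(u-s,z,\omega')\,d\omega'\,ds, \tag{4.3}$$

where

$$H(u',z,\omega')=z^\nu\big(\Pi_{-\nu}*\big[y^{d-1}F(u',y,\omega')\big]\big)(z).$$

The function $H$ vanishes for $z<R/2$. Since $2q\ge(s+2r)(1-\omega\cdot\omega')$, the condition $z\ge R/2$ forces $R\le s+2r$ and $1-\omega\cdot\omega'\le2s/R$. So the angular integral is over a set of measure at most $C\min(1,s/R)^\nu$. The same holds for every $\lambda$. The $s$-integral therefore converges for $\operatorname{Re}\lambda>-\nu-1$, which justifies the continuation leading to (4.3).

Next, $|(z\partial_z)^iH|\lesssim R^dF_{k'}(u',R)$ for $i\le k+1$. For $z\le4R$, this follows by moving derivatives from $\Pi_{-\nu}$ to $F$. For $z\ge4R$, it follows from $\Pi_{-\nu}(z-y)=(z-y)^{-\nu}/\Gamma(1-\nu)$. If $d$ is odd, $H$ vanishes for $z>2R$, so only $s\le4R$ contributes.

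Since $d=2\nu+1$, these bounds give (4.1) for $j=k=0$.

The fields $\partial_u$ and $\Omega$ commute with $G_0$. All derivatives of $\log z$ and $\log(s(s+2r))$ with respect to $s\partial_s$ and $r\partial_r$ are bounded, uniformly in $\omega'$. Thus these fields can be applied to the integrand of (4.3), with $u'$ fixed, at no cost. This proves (4.1) for $j=0$.

For $j=1$, split the $s$-integral smoothly over $1\le s\le2$. On the part $s\le2$, let $\partial_u$ fall on $F$. On the part $s\ge1$, integrate by parts in $s$, which gains a factor $s^{-1}$.

For (ii), use $u'$ as the integration variable in (4.3). Then $s(s+2r)=(t-u')^2-|x|^2$ and $q=t-u'-x\cdot\omega'$. These are homogeneous polynomials in $(t-u',x)$, comparable to $\rho^2$ and $\rho$. Each Cartesian derivative therefore gains $\rho^{-1}$. ∎

**Corollary 4.2.** *For $F$ as above and $j=0,1$, with all norms taken over $\{r\ge1\}$,*

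$$\|\partial_u^jG_0F\|_{k,a-1}+\sup r^\nu|\partial_u^jG_0F|_k\lesssim\|F\|_{k',1+a-j/2}.$$

*Proof.* The $R$-th kernel in (4.1) has $L^1_s$ norm at most $CR^{2-j/2}\min(1,R/r)^\nu$ and $L^2_s$ norm at most $CR^{3/2-j/2}(R/r)^\nu$.

Let $\mathsf F_R$ be the $L^2$ norm of $|F|_{k'}$ over $\{R/4\le r\le 4R\}$. After increasing $k'$, the Sobolev inequality at fixed $u$ bounds the $L^2_u$ norms of the shell suprema in (4.1) by $CR^{-d/2}\mathsf F_R$.

By Cauchy–Schwarz, the supremum in the statement is at most $C\sum_RR^{1-j/2}\mathsf F_R$, which suffices since $a>0$. By Young's inequality, the $L^2$ norm of $r^{a-1}|\partial_u^jG_0F|_k$ over $\{r\simeq R'\}$ is at most

$$C\sum_R(R'/R)^{\nu-\frac12+a}\min(1,R/R')^\nu\;R^{1+a-j/2}\mathsf F_R .$$

Since $0<\nu-\frac12+a<\nu$, Schur's test completes the proof. ∎

**Proposition 4.3.** *Let $F$ be smooth, compactly supported and vanishing near $\Sigma_0$. On each end, the function $e=\chi\mu GF-G_0(\chi\mu F)$ satisfies*

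$$\|e\|_{k,a-1}+\sup r^\nu|e|_k\lesssim\|F\|_{k',1}. \tag{4.4}$$

*Proof.* Let $\psi=\chi\mu GF$. By (2.4),

$$e=G_0\big([P,\chi]\mu GF-Q\psi+W\partial_u\psi\big)-\partial_uG_0(W\psi).$$

By (3.2), $\|GF\|_{k,-1}\lesssim\|F\|_{k',1}$. The same bound follows for

$$\big\|[P,\chi]\mu GF-Q\psi\big\|_{k,1+a},\qquad\|W\psi\|_{k,\frac12+a},\qquad\|\Box_\eta\psi\|_{k,1}.$$

Since $\partial_u\psi=\partial_uG_0\Box_\eta\psi$, Corollary 4.2 also gives

$$\|W\partial_u\psi\|_{k,1+a}\lesssim\|\partial_u\psi\|_{k,a-1}\lesssim\|\Box_\eta\psi\|_{k',\frac12+a}\lesssim\|F\|_{k',1}.$$

Now apply Corollary 4.2 to the formula for $e$. ∎

## 5. The mean value inequality

Fix $\tau_0$, and put $\rho_*=200R_0$. For $\rho_*\le\rho\le\tau_0$, define

$$\mathcal C(\rho)=\{|\tau-\tau_0|\le\rho,\ r\le\rho\},\qquad A_k[\phi](\rho)=\Big(\rho^{-d-1}\int_{\mathcal C(\rho)}|\phi|_k^2\Big)^{1/2}.$$

We treat $\phi$ and its derivatives together by means of an index $\ell\in\{0,1\}$. Whenever $\ell=1$, we assume (C). Set

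$$A^0_k=A_k,\qquad A^1_k[\phi](\rho)=\rho^{-1}\inf_{c\in\mathbb R}A_k[\phi-c](\rho),$$

$$|\phi|^0_k=|\phi|_k,\qquad|\phi|^1_k=r^{-1}\big(|\phi|_k-|\phi|\big).$$

These are seminorms. For $\rho'\le\rho$, trivially

$$A^\ell_k[\phi](\rho')\le(\rho/\rho')^{\nu+2}A^\ell_k[\phi](\rho). \tag{5.1}$$

**Theorem 5.1.** *Let $\phi$ be admissible and solve (1.1) in $\mathcal C(\rho)$. Then, with constants independent of $\tau_0$, $\rho$ and $\rho'$,*

$$A^\ell_k[\phi](\rho')\lesssim A^\ell_{k'}[\phi](\rho)\qquad\text{for }\rho_*\le\rho'\le\rho, \tag{5.2}$$

$$|\phi|^\ell_k\lesssim A^\ell_{k'}[\phi](\rho)\qquad\text{on }\Sigma_{\tau_0}\cap\{r\le\rho/16\}. \tag{5.3}$$

### 5.1 Comparison with a flat solution

**Lemma 5.2.** *Let $\phi$ be as in Theorem 5.1, and let $A=A_{k'}[\phi](\rho)$. Then*

$$|\phi|_k\lesssim(\rho/r)^\nu A\quad\text{on }\mathcal C(\rho/16). \tag{5.4}$$

*Moreover, there is an admissible $\hat p$ such that, for $\rho_*\le\rho'\le\rho/16$,*

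$$|\Box_g\hat p|_k\lesssim r^{\ell-2-a}\rho^{-\ell}A,\qquad A^\ell_k[\hat p](\rho')\lesssim\rho^{-\ell}A, \tag{5.5}$$

$$A_k[\phi-\hat p](\rho')\lesssim\Big((\rho'/\rho)^{\ell+1}+(\rho/\rho')^\nu\rho'^{-a}\Big)A. \tag{5.6}$$

*Proof.* **Localisation.** Choose cut-offs at scale $\rho$ as follows. The function $\theta(\tau)$ vanishes for $\tau\le\tau_0-\rho/4$ and equals $1$ for $\tau\ge\tau_0-\rho/8$. The function $\xi(r)$ equals $1$ for $r\le\rho/2$ and vanishes for $r\ge\rho$. Put $F=\xi[\Box_g,\theta]\phi$.

The function $\Box_g(\theta\phi)-F$ is supported in

$$\{\tau\ge\tau_0-\rho/4,\ r\ge\rho/2\}\cup\{\tau\ge\tau_0+\rho\}.$$

The causal future of this set misses $\mathcal C(\rho/16)$. Indeed, $t$ increases along causal curves in the ends, so a curve from the first set reaches $r=\rho/16$ only when $\tau\ge\tau_0+3\rho/16-1$. By (G3), $\phi=GF$ in $\mathcal C(\rho/16)$.

By (2.3) and (G2), $|F|_k\lesssim(\rho r)^{-1}|\phi|_{k+1}$. Together with (3.2), this gives

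$$\|F\|_{k,1}+\|GF\|_{k,-1}\lesssim\rho^\nu A. \tag{5.7}$$

**The flat solution.** On each end let $\psi_1=G_0(\chi\mu F)$. The Minkowskian region

$$U=\{|u-\tau_0|\le\rho/12,\ |x|\le\rho/12\}$$

contains the part of $\mathcal C(\rho/16)$ in that end, and Lemma 4.1(ii) applies on $U$. By the Sobolev and Cauchy–Schwarz inequalities,

$$\sum_RR^d\int(\chi\mu F)_k(u',R)\,du'\lesssim\rho^{1/2}\sum_{R\le2\rho}R^{\frac d2-1}\|F\|_{k',1}\lesssim\rho^{2\nu}A.$$

Hence

$$|\partial_{t,x}^\alpha\psi_1|\lesssim\rho^{-|\alpha|}A\quad\text{on }U,\qquad|\alpha|\le k+2. \tag{5.8}$$

In particular, $|\psi_1|_k\lesssim A$ there. For $r\ge R_0+1$, estimate (5.4) now follows from (4.4) and (5.7). For $r\le R_0+1$, it follows from (5.7) and the Sobolev inequality.

Let $p$ be the Taylor polynomial of $\psi_1$ of degree $\ell$ at $(t,x)=(\tau_0,0)$. The set $U$ is star-shaped about this point. By (5.8), on the part of $\mathcal C(\rho')$ in the end,

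$$|\psi_1-p|_k\lesssim(\rho'/\rho)^{\ell+1}A. \tag{5.9}$$

**The approximate solution.** If $\ell=0$, then $p$ is a constant on each end. We take $\hat p=\chi p$, and (5.5) is immediate.

If $\ell=1$, write $p=c_0+b_0(u-\tau_0)+r\beta(\omega)$, where $|c_0|\lesssim A$ and $|b_0|+|\beta|_{k+2}\lesssim A/\rho$. Define

$$y=-\beta\,r^{-\nu}\int_{R_0}^r r'^{\,\nu}\log\mu\;dr',\qquad\hat p=c_0+b_0(\tau-\tau_0)+\chi\,(r\beta+y),$$

where the integral is taken at fixed $(\tau,\omega)$. This function is admissible by (C) and (G3).

We have $y=O(1)A/\rho$ and $(\tilde D+\nu)y=-r\beta\log\mu$. By (2.1) and (2.3),

$$\Box_gp=-2\beta\,\partial_u\log\mu+O(r^{-1-a})A/\rho,\qquad\Box_gy=2\beta\,\partial_u\log\mu+O(r^{-2})A/\rho.$$

Also $\Box_g(\tau-u)=O(r^{-3})$. This proves the first bound in (5.5). The second follows from $|\hat p-c_0|_k\lesssim\rho'A/\rho$ on $\mathcal C(\rho')$.

**The error.** For both values of $\ell$, on $\mathcal C(\rho')\cap\{r\ge R_0+1\}$ we have

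$$\phi-\hat p=\mu^{-1}e+(\mu^{-1}-1)\psi_1+(\psi_1-p)+(p-\hat p),$$

with $e$ as in Proposition 4.3. By (4.4) and (5.7), the first term contributes at most $C\rho'^{-\nu-1}\rho'^{1-a}\rho^\nu A$ to the left side of (5.6). The second and fourth terms are bounded by $CA/r$, and contribute at most $CA/\rho'$. The third is bounded in (5.9).

On $\mathcal C(\rho')\cap\{r\le R_0+1\}$, we estimate $\phi$ by (5.7) and use $|\hat p|_k\lesssim A$. These contribute at most $C\rho'^{-\nu-1}\rho^\nu A$ and $C\rho'^{-d/2}A$. This proves (5.6). ∎

### 5.2 Proof of Theorem 5.1

Let $\delta=a/(\nu+3)$ and $M=A^\ell_{k'}[\phi](\rho)$. If $\ell=1$, we subtract a constant from $\phi$, so that $A\lesssim\rho^\ell M$ in both cases. For $\max(\rho_*,\rho^{1-\delta})\le\rho'\le\rho/16$, Lemma 5.2 gives

$$A^\ell_k[\phi-\hat p](\rho')\lesssim\big(\rho'/\rho+\rho^{-\delta}\big)M, \tag{5.10}$$

because $\delta(\nu+1)-a(1-\delta)\le-\delta$.

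**Step 1: the inequality with a small loss.** By (5.5), (5.10) and (5.1), estimate (5.2) holds whenever $\rho'\ge\rho^{1-\delta}$. Applying this $n$ times, it holds whenever $\rho'\ge\rho^{(1-\delta)^n}$, with $k'$ depending on $n$.

Fix $n$ with $(\nu+2)(1-\delta)^n\le\delta/2$, and use (5.1) for smaller $\rho'$. We obtain

$$A^\ell_k[\phi](\rho')\lesssim\rho^{\delta/2}A^\ell_{k'}[\phi](\rho)\qquad\text{for all }\rho_*\le\rho'\le\rho. \tag{5.11}$$

**Step 2: removal of the loss.** Put $\rho_j=2^{-j}\rho^{1-\delta}$. By Step 1 and (5.1), we may assume $\rho'\le\rho_0\le\rho/16$. Choose $J\ge0$ with $\rho_{J+1}<\rho'\le\rho_J$.

For $1\le j\le J$, let $\xi_j$ be a cut-off at scale $\rho_j$, equal to $1$ on $\mathcal C(\rho_j)$ and supported in $\mathcal C(\rho_{j-1})$. Define

$$w_0=\phi-\hat p,\qquad w_j=-G(\xi_j\Box_g\hat p)\quad(1\le j\le J).$$

We claim that

$$A^\ell_k[w_j](\rho_j)\lesssim\rho_j^{-\delta}M,\qquad0\le j\le J, \tag{5.12}$$

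with $k'$ independent of $j$. For $j=0$ this is (5.10). For $j\ge1$, estimate (5.5) gives $\|\xi_j\Box_g\hat p\|_{k,1}\lesssim\rho_j^{\nu+\ell-a}M$. The claim then follows from (3.2), since $A_k[w_j](\rho_j)\le\rho_j^{-\nu}\|w_j\|_{k,-1}$.

Each difference $w_{j-1}-w_j$ is admissible and solves (1.1) in $\mathcal C(\rho_j)$. Apply (5.11) to it on that cylinder, and use (5.12) and (5.1). This gives

$$A^\ell_k[w_{j-1}-w_j](\rho')\lesssim\rho_j^{-\delta/2}M.$$

These bounds are summable, uniformly in $J$. Since

$$\phi=\hat p+\sum_{j=1}^J(w_{j-1}-w_j)+w_J$$

and $\rho_J\simeq\rho'$, estimate (5.2) follows from (5.5) and (5.12).

**Step 3: the pointwise bound.** At a point of $\Sigma_{\tau_0}$ with $r\le\rho/16$, take $\rho'=\max(16r,\rho_*)\simeq r$. Apply (5.4) on $\mathcal C(\rho')$, after subtracting a constant if $\ell=1$. This gives $|\phi|^\ell_k\lesssim A^\ell_{k'}[\phi](\rho')$, and (5.3) follows from (5.2). ∎

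**Corollary 5.3.** *Let $\Lambda(T)>0$ be comparable at comparable values of $T$. Let $\phi$ be an admissible solution of (1.1) with $|\phi|_{k'}\le\Lambda(T)r^{-\nu}$ on $\mathcal M$. Then*

$$|\phi|^\ell_k\lesssim\Lambda(T)(T+r)^{-\nu-\ell}.$$

*Proof.* This is trivial if $r\ge\tau/32$ or $\tau\le2\rho_*$. Otherwise, apply (5.3) with $\tau_0=\tau$ and $\rho=\tau/2$. The hypothesis gives $A_{k'}[\phi](\rho)\lesssim\Lambda(T)T^{-\nu}$. ∎

## 6. Proof of Theorem 1.1

### 6.1 Decay of the radiation field

On the ends $T\simeq1+u$. Put $w_\beta=T^{-\beta}(T+r)^{-\nu}$, and for a weight $w$ define

$$I_j[w](u)=\sum_R\int_0^u(1+s)^{-j}R^{1+\nu}\Big(\frac R{s+R}\Big)^mw(u-s,R)\,ds.$$

For the weights used below, (4.1) shows that

$$|F|_{k'}\lesssim w\quad\Longrightarrow\quad r^\nu|\partial_u^jG_0F|_k\lesssim I_j[w].$$

We also note that

$$\sum_RR^{-\sigma}\Big(\frac R{T+R}\Big)^m\simeq\Lambda_\sigma(T),\qquad0<\sigma<\kappa+2. \tag{6.1}$$

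**Lemma 6.1.** *For $0<\sigma<\kappa+2$, $0\le\kappa'<\kappa+1$ and fixed $u_1$,*

$$I_0\big[r^{-\nu-1-\sigma}\mathbf 1_{u\le u_1}\big]\lesssim\Lambda_\sigma, \tag{6.2}$$

$$I_0\big[r^{-2-\kappa'}w_\beta\big]\lesssim\Lambda_{1+\kappa'}+T^{-\beta-\min(\kappa',a)}\qquad(\beta\ne1), \tag{6.3}$$

$$I_1\big[r^{-2}w_\beta\big]\lesssim T^{-\beta-1/2}\qquad(\beta<1). \tag{6.4}$$

*Proof.* Estimate (6.2) follows from (6.1). For the other two, split $I_j[r^{-2-\kappa'}w_\beta]$ at $s=u/2$, and put $b=\min(\kappa',a)$.

The part $s\le u/2$ is bounded by

$$CT^{-\beta}\sum_RR^{\nu-1-b}(T+R)^{-\nu}\min(R,T)^{1-j/2}\lesssim T^{-\beta-b-j/2},$$

where we used $b+j/2<1\le\nu$. By (6.1), the part $s\ge u/2$ is bounded by

$$CT^{-j}\Lambda_{1+\kappa'}(T)\int_0^u(1+u')^{-\beta}du'.$$

The integral is bounded if $\beta>1$, and is at most $CT^{1-\beta}$ if $\beta<1$. Since $\Lambda_{1+\kappa'}\lesssim T^{-1-b}$, both estimates follow. ∎

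### 6.2 The initial data

Normalise $E_{\gamma,N}[\phi]=1$. Each estimate below holds for every $k$, provided that $N$ is large in terms of $k$. Only finitely many steps will be used.

On each end, let $\psi_0$ be a Taylor polynomial of $\chi\mu\phi$ in $\tau$ at $\tau=0$, of sufficiently high degree, multiplied by a cut-off in $\tau$ supported in $\{\tau\le1\}$. The data bound and (2.3) give

$$|\psi_0|_k\lesssim\min(1,r^{1-\gamma})\,r^{-\nu},\qquad|(\tilde D+\nu)\psi_0|_k\lesssim r^{-\nu-\gamma},\qquad|P\psi_0|_k\lesssim r^{-\nu-1-\gamma}.$$

The function $\psi=\chi\mu\phi-\psi_0$ vanishes to high order on $\Sigma_0$. We extend it by zero. Then $f=P\psi$ satisfies

$$|f|_k\lesssim r^{-\nu-1-\gamma}\mathbf 1_{u\le2}+\mathbf 1_{r\le R_0+1}|\phi|_{k+1}. \tag{6.5}$$

Write $\mathrm H(\beta)$ for the statement that $|\phi|_k\lesssim T^{-\beta}r^{-\nu}$ on $\mathcal M$.

Since $\mathcal E_k[\phi]\lesssim1$, estimate (3.2) and the Sobolev inequality give $|\phi|_k\lesssim r^{1/2-\nu}$. Hence

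$$|\Box_\eta\psi|_k\lesssim r^{-\nu-1-\min(\gamma,1/2)}.$$

Estimate (4.1) now yields $r^\nu|\psi|_k\lesssim T$. This proves $\mathrm H(-1)$.

### 6.3 The iteration

Let $\gamma_*=\min(\gamma,m)$. Suppose that $\mathrm H(\beta)$ holds, where $\beta<\gamma_*$ and $\beta\ne\frac12,1$. We claim that

$$r^\nu|\phi|_k\lesssim\Lambda_\gamma(T)+T^{-\beta-a}. \tag{6.6}$$

By Corollary 5.3, $|\phi|_k\lesssim w_\beta$, and hence $|\psi|_k\lesssim w_\beta$. This proves (6.6) for $r\le R_0+1$. It remains to estimate $\psi$.

**The case $\kappa>0$.** By (6.5) and the definition of the order,

$$|\Box_\eta\psi|_k\lesssim r^{-\nu-1-\gamma}\mathbf 1_{u\le2}+r^{-2-\kappa}w_\beta .$$

The claim follows from (6.2) and (6.3), since $\Lambda_{1+\kappa}\lesssim\Lambda_\gamma$ and $a\le\kappa$.

**The case $\kappa=0$.** Here $\beta<\gamma\le1$, and we use (2.4). The term $G_0(f-Q\psi)$ is estimated by (6.2) and by (6.3) with $\kappa'=a$. The term $\partial_uG_0(W\psi)$ is estimated by (6.4).

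For the remaining term, (2.3) and (6.5) give

$$|(\tilde D+\nu)\partial_u\psi|_k\lesssim r^{-1}w_\beta+r^{-\nu-\gamma}\mathbf 1_{u\le2}.$$

Integrate along $\Sigma_\tau$ from $r=R_0$, where $\psi$ vanishes. This yields

$$|\partial_u\psi|_k\lesssim\min(r,T)^{-1/2}w_\beta,$$

and therefore

$$|W\partial_u\psi|_k\lesssim r^{-5/2}w_\beta+r^{-2}w_{\beta+1/2}.$$

By (6.3), $r^\nu|G_0(W\partial_u\psi)|_k\lesssim\Lambda_1+T^{-\beta-a}$. This proves (6.6).

If $\beta+a<\gamma_*$, then (6.6) gives $\mathrm H(\beta+a)$. Start from $\beta=-1$. Since $a$ is irrational, the values $\frac12$ and $1$ never occur. After finitely many steps $\beta+a\ge\gamma_*$, and (6.6) becomes $r^\nu|\phi|_k\lesssim\Lambda_\gamma(T)$. Corollary 5.3 with $\ell=0$ now gives (1.2).

### 6.4 The derivatives

Assume (C). Corollary 5.3 with $\ell=1$ gives

$$|\phi|^1_k\lesssim\Lambda_\gamma(T)(T+r)^{-\nu-1}.$$

This proves (1.3) for bounded $r$, and for the terms $r^{-1}|Z\phi|_k$ everywhere.

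Since $\Box_g$ has no zeroth order term, (2.3) gives $|(\tilde D+\nu)\partial_u\phi|_k\lesssim|\phi|^1_{k+2}$. Integrating along $\Sigma_\tau$ from $r=R_0$,

$$r^\nu|\partial_u\phi|_k\lesssim\Lambda_\gamma(T)\,T^{-\nu-1}\min(r,T)^\nu .$$

This completes the proof of (1.3), and of Theorem 1.1. ∎

## 7. Proof of Theorem 1.2

Put $\gamma=1+\kappa$. It suffices to treat $j=0$. Indeed, $\phi(t,0)\to0$ by Theorem 1.1, so a better bound for $\partial_t\phi(t,0)$ could be integrated from infinity.

We use a spacelike, time-translation invariant hyperboloidal foliation of $\mathbb R^{1+d}$ with $\tau=u-\frac2{1+r}$ for $r\ge R_0$. Let $\psi_0$ be the flat solution whose Cauchy data at $t=3$ are $(0,f_0)$, where $f_0\ge0$ is smooth, radial, non-zero and supported in the unit ball. Its data on $\Sigma_0$ are compactly supported. By the classical formulas, $\psi_0(t,0)$ vanishes for large $t$ if $d$ is odd, and is asymptotic to a non-zero multiple of $t^{-2\nu}$ if $d$ is even.

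If $d$ is even and $\gamma>\nu$, Minkowski spacetime is therefore the required example. We assume from now on that $d$ is odd or $\gamma\le\nu$.

### 7.1 The metric

The radiation field $\Psi_0(u)=\lim_{r\to\infty}r^\nu\psi_0$ vanishes for $u\le2$. It is not identically zero, since all the energy of a free wave is radiated. So we can choose $u_1$ and $b\in C_c^\infty((1,u_1))$ with $\int b'\Psi_0\,du\ne0$.

Let $\zeta(r)$ be smooth and vanish for $r\le R_0$. For large $r$, let

$$\zeta(r)=\begin{cases}r^{-\nu}\log r,& d\text{ even and }\gamma=\nu,\\ r^{-\gamma}\cos(\log r),&\text{otherwise}.\end{cases}$$

For small $\epsilon>0$, set

$$\mu=1+\epsilon\,b(u)\zeta(r),\qquad g=-du^2-2\,du\,dr+r^2\mu^{2/\nu}g_{\mathbb S^{d-1}}.$$

This $\mu$ agrees with the function defined in (G1), and $g$ has the asymptotic form assumed in [M]. On radial functions $P=\Box_\eta-V$, where

$$V=\frac{\Box_\eta\mu}\mu=\epsilon\big(b'(u)n(r)+O(r^{-\gamma-3/2})\big),\qquad n=-2\Big(\zeta'+\frac\nu r\zeta\Big)=O(r^{-\gamma-1}).$$

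The angular part of $g^{-1}-\eta^{-1}$ has coefficients $O(r^{-\gamma-3/2})$. Thus $g$ has order $\kappa$. Conditions (G1)–(G3) and (C) hold, with all smooth functions admissible.

To verify (ILED), note that $g=\eta$ for $\tau\ge u_1$. On $\{\tau\le u_1\}$, use the standard energy estimates on compact domains of dependence together with Lemma 3.1. They control the local norms of $\phi$, and also $\int_{\Sigma_{u_1}}r^{-2}|\phi|_{k+1}^2$, by the data and the source. The latter integral bounds the energy fluxes of the derivatives of $\phi$ through $\Sigma_{u_1}$.

On $\{\tau\ge u_1\}$, use Morawetz's estimate in Minkowski spacetime [Mor, DR], commuted with translations. All constants are uniform in $\epsilon$.

### 7.2 The tail

Let $\phi$ solve (1.1) with the data of $\psi_0$ on $\Sigma_0$, and put $\psi=\mu\phi$. Then $\psi$ is radial and

$$\psi=\psi_0+G_0(V\psi).$$

By Theorem 1.1, $|\psi|_k\lesssim r^{-\nu}$ uniformly in $\epsilon$. By (6.2), $r^\nu|\psi-\psi_0|\lesssim\epsilon$.

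The equation gives $\partial_uD(r^\nu\psi)=O(r^{-1})$. We integrate this from $u=1$, where $\psi$ vanishes for large $r$. It follows that

$$r^\nu\psi=\Psi(u)+O(r^{-1})\quad\text{for }1\le u\le u_1,\qquad|\Psi-\Psi_0|\lesssim\epsilon .$$

Fix $\epsilon$ so small that $\int b'\Psi\,du\ne0$. We have

$$V\psi=\epsilon\,b'\Psi\,r^{-\nu}n+O(r^{-\nu-\gamma-3/2})\,\mathbf 1_{1\le u\le u_1}.$$

Estimate (4.1) with $j=k=0$ is valid at $r=0$. Together with (6.1), it shows that the error term contributes at most $Ct^{-\nu}\Lambda_{\gamma+1/2}(t)$ to $\phi(t,0)$. Both this contribution and $\psi_0(t,0)$ are $o(t^{-\nu}\Lambda_\gamma(t))$.

At $r=0$ we have $z=s/2$ in (4.3). Hence, for some $c\ne0$,

$$\phi(t,0)=c\int b'(u)\Psi(u)\,(t-u)^{-\nu}\,\mathsf h\Big(\frac{t-u}2\Big)du+o\big(t^{-\nu}\Lambda_\gamma(t)\big),\qquad\mathsf h=\Pi_{-\nu}*(y^\nu n). \tag{7.1}$$

**The oscillating case.** Here $y^\nu n(y)$ differs from

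$$-2\operatorname{Re}\big(\Gamma(\nu-\gamma+1+i)\,\Pi_{\nu-\gamma-1+i}(y)\big)$$

by a compactly supported distribution. The convolution of that distribution with $\Pi_{-\nu}$ vanishes for large $z$ if $d$ is odd, and is bounded by $Cz^{-\nu}$ if $d$ is even. Therefore

$$\mathsf h(z)=-2\operatorname{Re}\Big(\frac{\Gamma(\nu-\gamma+1+i)}{\Gamma(1-\gamma+i)}\,z^{-\gamma+i}\Big)+o(z^{-\gamma}).$$

The ratio of Gamma functions is finite and non-zero. By (7.1),

$$\phi(t,0)=\operatorname{Re}\big(c'\,t^{-\nu-\gamma+i}\big)+o(t^{-\nu-\gamma}),\qquad c'\ne0.$$

**The logarithmic case.** Here $y^\nu n(y)=-2/y$ for large $y$. Split the convolution smoothly over $z/4\le y\le z/2$. The part near $y=z$ is bounded by $Cz^{-\nu}$, by scaling. The other part gives

$$\mathsf h(z)=-\frac2{\Gamma(1-\nu)}\,z^{-\nu}\log z+o(z^{-\nu}\log z).$$

Since $\nu$ is a half-integer, the coefficient is non-zero. By (7.1), $\phi(t,0)$ is asymptotic to a non-zero multiple of $t^{-2\nu}\log t$.

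In both cases $\limsup_{t\to\infty}t^\nu\Lambda_\gamma(t)^{-1}|\phi(t,0)|>0$. ∎
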